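\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Ivrii's conjecture for piecewise algebraic billiards]
{On Ivrii's conjecture for piecewise algebraic billiards in Euclidean and Hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ivrii's conjecture says that the periodic trajectories of a billiard form a set of measure zero. We prove it, for all periods and in all dimensions, for every semi-algebraic domain in Hyperbolic space. In Euclidean space we prove it for semi-algebraic domains none of whose walls contains the absolute, and for domains bounded by spheres and hyperplanes. In particular, every semi-algebraic domain in $\R^n$ satisfies the conjecture for all but finitely many Euclidean metrics, up to scale. For the same domains we prove Plakhov's invisibility conjecture. On the Sphere we show that the length of an open family of periodic trajectories is a multiple of $\pi$.
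\end{abstract}

\maketitle

\section{\bf Introduction}

Let $\Sigma$ be the Euclidean space, the Hyperbolic space or the Sphere, of dimension $n\ge2$ and of curvature $K=0,-1,+1$ respectively. We study periodic trajectories of the billiard in an open set $\Omega\subset\Sigma$. The set $\Omega$ is assumed to be semi-algebraic, that is, given by a finite Boolean combination of polynomial inequalities. In the Hyperbolic case this notion is the same in all the standard models. The set need not be convex, and its boundary may have corners.

Ivrii \cite{I} proved Weyl's two-term asymptotics for the eigenvalues of the Laplacian under the condition that periodic billiard trajectories have measure zero. He conjectured that this condition always holds in Euclidean space. The conjecture is known for period three \cite{R}, \cite{S}, \cite{V}, \cite{Wo}, and for period four in the plane \cite{GK}. Period three on the Hyperbolic plane and on the two-dimensional Sphere is treated in \cite{BKNZ}; on the Sphere there are counterexamples. For all periods the conjecture is known for generic domains \cite{PS} and for some special classes, such as convex domains with analytic boundary (see \cite{SV}). Related questions are collected in \cite{O}.

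Two earlier results on algebraic boundaries are closest to this paper, and both are planar. Glutsyuk \cite{G1} proved the conjecture for \emph{odd} periods when the boundary consists of arcs of algebraic curves avoiding the two isotropic points at infinity. Weinreich \cite{We} proved it for all periods for an algebraic curve with generic coefficients. Theorem \ref{all} below contains both of these results on real billiards.

\begin{definition}\label{def}
After discarding a closed semi-algebraic set of dimension at most $n-2$, the boundary $\partial\Omega$ becomes a real analytic hypersurface with finitely many components \cite{BCR}. We call them faces. The complex Zariski closure of a face is irreducible of dimension $n-1$, and we call it a wall.

For $\Sigma=\R^n$ a wall is the zero set of an irreducible real polynomial. The wall is called circular if the top degree part of this polynomial is divisible by $x_1^2+\dots+x_n^2$, that is, if the projective closure of the wall contains the absolute.
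\end{definition}

\begin{theorem}\label{all}
Let $\Omega\subset\Sigma$ be an open semi-algebraic set. The periodic billiard trajectories in $\Omega$ form a set of measure zero in each of the following cases:
\begin{enumerate}[(A)]
\item $\Sigma$ is the Hyperbolic space;
\item $\Sigma=\R^n$ and no wall is circular;
\item $\Sigma=\R^n$ and every wall is a sphere or a hyperplane.
\end{enumerate}
On the Sphere, the periodic trajectories whose length is not a multiple of $\pi$ form a set of measure zero.
\end{theorem}

A polynomial has only finitely many positive definite quadratic factors, up to scale. So case (B) gives:

\begin{corollary}
For any open semi-algebraic set in $\R^n$, Ivrii's conjecture holds with respect to all but finitely many Euclidean metrics, counted up to scale.
\end{corollary}

Together with Ivrii's theorem \cite{I} we get Weyl's conjecture for these domains.

\begin{corollary}
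In cases (A)--(C), let $\Omega$ be a bounded domain with $C^\infty$ boundary. Then the number of Dirichlet (sign $-$) or Neumann (sign $+$) eigenvalues not exceeding $\lambda^2$ is
$$
\frac{\omega_n|\Omega|}{(2\pi)^n}\,\lambda^n\mp\frac{\omega_{n-1}|\partial\Omega|}{4(2\pi)^{n-1}}\,\lambda^{n-1}+o(\lambda^{n-1}),
$$
where $\omega_n$ is the volume of the unit ball in $\R^n$.
\end{corollary}

A trajectory is called \emph{invisible} if it comes from infinity, makes a finite positive number of reflections, and leaves along the oriented geodesic along which it came. Plakhov \cite{P} conjectured that such trajectories have measure zero; see \cite{G1} for the relation to Ivrii's conjecture.

\begin{theorem}\label{invisible}
In cases (A)--(C) the invisible trajectories form a set of measure zero.
\end{theorem}

\begin{remark}
The Hyperbolic result covers all semi-algebraic domains, but the Euclidean one does not. We do not prove the conjecture when there is a circular wall other than a sphere, or when spheres occur together with other curved walls.
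\end{remark}

The method comes from the work of Bialy and Mironov \cite{BM} on magnetic billiards. They find an algebraic expression which equals a \emph{non-zero constant} on a real arc. They then continue it along the complexified curve to a point where it has to vanish. We apply this argument to the variety of periodic trajectories instead of a curve. The constant is the perimeter, whose constancy is classical and is used, for example, in \cite{GK}. We continue it to complex polygons with isotropic sides, and such sides have length zero. Degeneration to isotropic sides appears in \cite{G1}, where the two isotropic directions of the plane alternate and so exclude odd periods. Following the perimeter removes the restrictions on the period and on the dimension. In case (C) the vertices may escape to infinity, and a further argument is needed.

For $K=\pm1$ we view $\Sigma$ in the quadric $\{\ip xx=K\}\subset\R^{n+1}$, where the scalar product is Euclidean for $K=1$ and has signature $(n,1)$ for $K=-1$. Scalar products are extended \emph{bilinearly} to all fields containing $\R$. The tangent space $T_x$ is $x^\perp$ for $K\neq0$ and the whole space for $K=0$. A vector $e\ne0$ is isotropic if $\ip ee=0$.

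\section{\bf Reflective families}\label{families}

For every wall $X$ fix a real polynomial $P$ vanishing on $X$, whose gradient $\nu$ along $\Sigma$ is not identically zero on $X$. The field $\nu$ is polynomial. We add its zeros on the faces in $X$ to the discarded set. Then $\ip\nu\nu$ is positive on these faces, so it does not vanish identically on $X$. The reflection at $x\in X$ is
$$
\sigma_xv=v-2\,\frac{\ip v{\nu(x)}}{\ip{\nu(x)}{\nu(x)}}\,\nu(x).
$$
The geodesic flow for time $\ell$ takes $(x,v)$ to $(Cx+Sv,\;Cv-KSx)$, where
$$
(C,S)=(1,\ell),\quad(\cosh\ell,\sinh\ell),\quad(\cos\ell,\sin\ell)
$$
for $K=0,-1,1$ respectively. In all cases $C^2+KS^2=1$.

\begin{definition}
Let $\Gamma_j$, $j\in\mathbf Z/k$, be faces. Let $U$ be a non-empty connected open semi-algebraic set of pairs $(x_0,v_0)$, where $x_0\in\Gamma_0$ and $v_0\in T_{x_0}$ is a unit vector. A reflective family on $U$ consists of points $x_j\in\Gamma_j$, unit vectors $v_j\in T_{x_j}$ and real numbers $\ell_j$, depending analytically on $(x_0,v_0)$, such that
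\begin{equation}\label{step}
x_{j+1}=C_jx_j+S_jv_j,\qquad v_{j+1}=\sigma_{x_{j+1}}(C_jv_j-KS_jx_j)
\end{equation}
for all $j\in\mathbf Z/k$. Here $C_j,S_j$ correspond to $\ell_j$, and we require $x_j,v_j,C_j,S_j$ to be semi-algebraic. The perimeter of the family is $L=\sum\ell_j$.
\end{definition}

Notice that $\dim U=2n-2$, and that the numbers $\ell_j$ may have either sign.

\begin{proposition}\label{constant}
The perimeter of a reflective family is constant on $U$.
\end{proposition}

\begin{proof}
Put $w_j=C_jv_j-KS_jx_j$. Then $dx_{j+1}=w_j\,d\ell_j+C_j\,dx_j+S_j\,dv_j$. Taking the scalar product with $w_j$ we get the first variation formula
$$
\ip{w_j}{dx_{j+1}}=d\ell_j+\ip{v_j}{dx_j}.
$$
The vector $v_{j+1}-w_j$ is normal to $\Gamma_{j+1}$, so the left side equals $\ip{v_{j+1}}{dx_{j+1}}$. Summing over $j$ gives $dL=0$.
\end{proof}

\subsection{Main result and examples}
The theorems of the Introduction follow from one statement.

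\begin{theorem}\label{main}
In cases (A), (B) and (C) the perimeter of every reflective family is zero. On the Sphere it is a multiple of $\pi$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{all} and \ref{invisible}]
The billiard map acts on pairs $(x,v)$, where $x$ lies on a face and $v$ is a transversal unit vector pointing into $\Omega$. We define it where the geodesic first returns to $\partial\Omega$ transversally at a point of a face. It is a local analytic diffeomorphism, and it is semi-algebraic by the Tarski--Seidenberg theorem. The trajectories which at some step touch a face or hit the discarded set form a countable union of semi-algebraic sets of lower dimension, and can be ignored.

For each $k$, the set of fixed points of the $k$-th iterate is semi-algebraic. Hence it differs from its interior by a set of measure zero. A small neighborhood of an interior point carries a reflective family with all $\ell_j>0$. By Theorem \ref{main} the interior is empty in cases (A)--(C), and on the Sphere it consists of trajectories with length in $\pi\mathbf Z$. This proves Theorem \ref{all}.

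Similarly, suppose that the invisible trajectories with $k$ reflections have positive measure. Then they contain an open set. Let $x_0,\dots,x_{k-1}$ be the reflection points; clearly $k\ge2$. Let $\ell_{k-1}$ be the signed distance from $x_{k-1}$ to $x_0$ along the oriented geodesic carrying the incoming and outgoing rays. This gives a reflective family, and $L\ge0$ by the triangle inequality. Equality would force the broken line $x_0\dots x_{k-1}$ to continue the incoming ray, which is impossible after a transversal reflection at $x_0$. So $L>0$, contrary to Theorem \ref{main}.
\end{proof}

\noindent{\bf Example 1.} Hyperplanes, graphs of polynomials and quadrics other than spheres are not circular. Neither is a plane curve with a polynomial parametrization, because its only point at infinity is real. So case (B) covers all plane domains bounded by polynomial splines. It also covers the domain $\{x_1^4+\dots+x_n^4<p(x)\}$ for every cubic polynomial $p$.

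\medskip
\noindent{\bf Example 2.} Take two or more hard balls with arbitrary masses and radii in a semi-algebraic vessel. Every wall of the configuration space is invariant under translations in some real direction. The same is then true for every factor of the top degree part of its equation, so the wall is not circular. Thus the periodic motions have measure zero.

\medskip
\noindent{\bf Example 3.} In an octant of the two-dimensional Sphere almost every trajectory closes up after three reflections and has length $\pi$. So the exception on the Sphere cannot be removed.

\section{\bf Proof of the main theorem}\label{proofmain}

Fix a reflective family, and let $X_j$ be the wall containing $\Gamma_j$. Let $\mathcal K$ be the field generated over $\C$ by the coordinates of all $x_j,v_j$ and by all $C_j,S_j$, regarded as analytic functions on $U$. These functions are semi-algebraic, so $\mathcal K$ is a finite extension of $\C(x_0,v_0)$.

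We carry out the analytic continuation by expanding the elements of $\mathcal K$ in series. Let $\kappa$ be an algebraically closed field of infinite transcendence degree over $\C$, and let
$$
\F=\bigcup_{m\ge1}\kappa((\epsilon^{1/m}))
$$
be the field of Puiseux series. It is algebraically closed. For $a\in\F$ put $|a|=2^{-\operatorname{ord}a}$. This absolute value is ultrametric and equals $1$ on non-zero constants. If $|a|\le1$ we call $a$ \emph{finite} and denote by $\bar a\in\kappa$ its value at $\epsilon=0$. We call $a$ \emph{even} if $a\in\kappa((\epsilon^2))$, and \emph{odd} if $a\in\epsilon\,\kappa((\epsilon^2))$.

\begin{theorem}\label{limit}
There is an embedding of fields $\mathcal K\to\F$, identical on $\C$, with the following properties.
\begin{enumerate}[(i)]
\item In cases (A), (B) and on the Sphere, $|S_j|<1$ for all $j$.
\item In case (C), all $S_j$ are odd.
\end{enumerate}
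\end{theorem}

Part (i) is proved in Section \ref{isotropic} and part (ii) in Section \ref{spheres}.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{constant}, one of the identities
$$
\sum_jS_j=L,\qquad\prod_j(C_j+S_j)=e^{L},\qquad\prod_j(C_j+iS_j)=e^{iL}
$$
holds in $\mathcal K$, for $K=0,-1,1$ respectively. Its right side is a complex number, and the identity remains true in $\F$.

In the situation of (i) we have $\bar S_j=0$, and hence $\bar C_j=\pm1$. Setting $\epsilon=0$ we get $L=0$, $e^L=\pm1$ or $e^{iL}=\pm1$ respectively. Since $L$ is real, this is the claim. In case (C) the constant $L$ is an odd series, so it is zero.
\end{proof}

\section{\bf The isotropic limit}\label{isotropic}

For a point $y$ with coordinates in $\kappa$ on a complex variety, let $\dim y$ be the transcendence degree of $\C(y)$. This is the dimension of the smallest complex subvariety containing $y$.

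If $e\in T_x$ is isotropic, then the line $\{x+\tau e\}$ lies in the complexification of $\Sigma$. We call it an isotropic line. The isotropic directions $[e]$ at a given point form a quadric of dimension $n-2$. It is irreducible and spans $T_x$ for $n\ge3$, and it consists of two points for $n=2$. Hence the variety of isotropic lines has pure dimension $2n-3$. An isotropic line $\Lambda$ over $\kappa$ is called \emph{generic} if $\dim\Lambda=2n-3$, where $\Lambda$ is regarded as a point of this variety.

\begin{lemma}\label{generic}
Let $x$ be a $\kappa$-point of a wall $X$, and let $e\in T_x$ be isotropic. The line $\Lambda=\{x+\tau e\}$ is generic if and only if $\dim(x,[e])=2n-3$. In this case $\ip{\nu(x)}{\nu(x)}\neq0$.
\end{lemma}

\begin{proof}
We always have $\dim\Lambda\le\dim(x,[e])\le(n-1)+(n-2)$, which gives one implication.

Suppose that $\dim(x,[e])=2n-3$. Then $\dim x=n-1$, so $\ip{\nu(x)}{\nu(x)}\ne0$. Also $[e]$ has transcendence degree $n-2$ over $\C(x)$. We claim that $\ip{\nu(x)}e\ne0$. For $n\ge3$ this holds because a hyperplane section of the quadric of isotropic directions has dimension $n-3$. For $n=2$ it holds because every vector of $T_x$ orthogonal to $e$ is proportional to $e$.

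So $P$ does not vanish identically on $\Lambda$, and $\Lambda\cap X$ is finite. Therefore $x$ is algebraic over $\C(\Lambda)$, and $\dim\Lambda=2n-3$.
\end{proof}

For a vector or a matrix over $\F$ let $\|\cdot\|$ be the largest absolute value of its entries. Let $(x,v)$ be a point of $\Sigma$ with a unit tangent vector, both over $\F$, such that $\|x\|\le1$ and $\|v\|>1$. Write $v=e/\delta$ with $\|e\|=1$ and $|\delta|<1$. Then $\ip ee=\delta^2$, so $\bar e\in T_{\bar x}$ is isotropic. We call $[\bar e]$ the \emph{limit direction} and $\{\bar x+\tau\bar e\}$ the \emph{limit line}.

\begin{definition}
The pair $(x,v)$ is called regular if $\|x\|\le1$, $\|v\|>1$ and its limit line is generic.
\end{definition}

The next two lemmas show that regularity survives a reflection and a flight.

\begin{lemma}\label{reflection}
If $(x,v)$ is regular and $x$ lies on a wall, then $(x,\sigma_xv)$ is regular.
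\end{lemma}

\begin{proof}
By Lemma \ref{generic}, $\ip{\nu(\bar x)}{\nu(\bar x)}\ne0$. So the matrix $\sigma_x$ is finite, and its value at $\epsilon=0$ is the involution $\sigma_{\bar x}$. Hence $\|\sigma_xv\|=\|v\|$, and the new limit direction is $[\sigma_{\bar x}\bar e]$. The pairs $(\bar x,[\bar e])$ and $(\bar x,[\sigma_{\bar x}\bar e])$ generate the same field. By Lemma \ref{generic} the new limit line is generic.
\end{proof}

\begin{lemma}\label{flight}
Let $(x,v)$ be regular. Let $C,S\in\F$ satisfy $C^2+KS^2=1$, with $C=1$ if $K=0$. Suppose that $x'=Cx+Sv$ lies on a wall $X$, which is not circular if $K=0$. Then $|S|<1$ and the pair $(x',\,Cv-KSx)$ is regular.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the limit line of $(x,v)$. We first show that $\|Sv\|\le1$. Suppose not. Then
$$
\|Cx\|\le\max(1,|S|)<\|Sv\|.
$$
So the projective point $[x':1]$ becomes $[\bar e:0]$ at $\epsilon=0$. Thus $[\bar e]$ belongs to the part at infinity of the projective closure of $X$. This is a complex variety of dimension $n-2$.

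Case 1. Let $K\ne0$. The isotropic lines with a given direction $[e]$ are the points of the quadric $\ip xx=K$ in $e^\perp/e$, which has dimension $n-2$. Hence
$$
\dim[\bar e]\ge\dim\Lambda-(n-2)=n-1,
$$
a contradiction.

Case 2. Let $K=0$. The lines with a given direction form a variety of dimension $n-1$, so $\dim[\bar e]\ge n-2$. The top degree part of the equation of $X$ vanishes at $\bar e$. Hence it vanishes on a whole component of the quadric $\ip ee=0$. For $n\geq 3$ there is only one component. For $n=2$ the two components are complex conjugate and the equation is real. In both cases $X$ is circular, a contradiction.

So $\|Sv\|\le1$. Since $\|v\|>1$, we get $|S|<1$ and $\bar C=\pm1$. The point $x'$ is finite, and $\bar x'=\pm\bar x+\tau\bar e$ for some $\tau\in\kappa$. The vector $Cv-KSx$ has the same norm and limit direction as $v$. So the new limit line is $\pm\Lambda$, which is generic.
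\end{proof}

\begin{proof}[Proof of Theorem \ref{limit}(i)]
We construct the embedding, which will also be used in case (C). Choose a $\kappa$-point $x\in X_0$ with $\dim x=n-1$, and an isotropic vector $f\in T_x$ algebraic over $\C(x)$. The isotropic vectors $e\in T_x$ with $2\ip ef=1$ form an affine chart of the quadric of isotropic directions. Choose such an $e$ over $\kappa$ with $\dim(x,[e])=2n-3$, and put
\begin{equation}\label{start}
v=\epsilon^{-1}e+\epsilon f.
\end{equation}
Then $\ip vv=1$, and $(x,v)$ is regular by Lemma \ref{generic}.

We have $\epsilon^{-1}=2\ip vf$ and $e=\epsilon v-\epsilon^2f$. So the field $\C(x,v)$ has transcendence degree $2n-2$. The unit sphere in $T_x$ is an irreducible quadric of dimension $n-1$. Hence the variety of unit vectors based on $X_0$ has exactly one component dominating $X_0$, and its dimension is $2n-2$. Both $(x,v)$ and $(x_0,v_0)$ are generic points of this component. So the substitution $(x_0,v_0)\mapsto(x,v)$ embeds $\C(x_0,v_0)$ into $\F$. Since $\F$ is algebraically closed, the embedding extends to $\mathcal K$.

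From now on we regard $x_j,v_j,C_j,S_j$ as series. They satisfy (\ref{step}), and $x_j\in X_j$. The pair $(x_0,v_0)$ is regular. Under the assumptions of (i), Lemmas \ref{flight} and \ref{reflection} show by induction that every pair $(x_j,v_j)$ is regular and that $|S_j|<1$.
\end{proof}

\section{\bf Spheres and proof of Theorem \ref{limit}(ii)}\label{spheres}

In this Section $K=0$ and all the walls are spheres and hyperplanes. Lemma \ref{flight} fails for a sphere, since one of the two intersection points goes to infinity. So we must describe all the lines which can arise afterwards. The symbol $O(t)$ denotes a scalar, a vector or a matrix over $\F$ of norm at most $t$.

By a \emph{line} we now mean a set $\{x+\ell v:\ell\in\F\}$ together with its unit vector $v$. It is regular if $(x,v)$ is regular for one, and hence for every, finite point $x$ on it. For a real point $c$ put
$$
M_c=(x-c)\wedge v,\qquad
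\mu_c=\sum_{a<b}(M_c)_{ab}^2=\ip{x-c}{x-c}-\ip{x-c}v^2 .
$$
These are the angular momentum and the squared distance to $c$. They do not depend on the choice of $x$ on the line, and they are preserved by reflection in a sphere centered at $c$. A real orthogonal matrix $G$ acts on bivectors, preserving the norm and the sum of squares. We also have
\begin{equation}\label{shift}
M_b=M_c+(c-b)\wedge v .
\end{equation}
Every line contains a point $c+q$ with
\begin{equation}\label{foot}
\|q\|=\|M_c\|/\|v\| .
\end{equation}
Indeed, choose an index $a$ with $|v_a|=\|v\|$ and take the point with $q_a=0$.

\begin{definition}\label{admissible}
Admissible lines form the smallest class with the following two properties.

1. Regular lines are admissible.

2. Take an admissible line with unit vector $v^*$, and put $\rho=\|v^*\|$. Let $M^*,\mu^*$ be its angular momentum and squared distance with respect to a real point $c^*$, and suppose that $|\mu^*|=\rho^2$. Then every line satisfying
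\begin{equation}\label{derived}
M_c=GM^*+O(1/\rho),\qquad v=\lambda\,(\mu^*)^m\bigl(Gv^*+O(1/\rho)\bigr)
\end{equation}
is admissible. Here $m\ge1$ is an integer, $c$ is a real point, $\lambda\ne0$ is a real number and $G$ is a real orthogonal matrix.

In the second case we call the line derived, with vertex $c$, level $m$ and scale $\rho$. The first line is called its parent.
\end{definition}

\begin{lemma}\label{size}
An admissible line contains a finite point and has $\|v\|>1$. Its limit direction is not orthogonal to any non-zero real vector. For every real point $b$,
\begin{equation}\label{key}
|\mu_b|=\|M_b\|^2>1 .
\end{equation}
Moreover $\|M_b\|=\|v\|$, unless the line is derived and $b$ is its vertex. In that case $\|M_b\|=\rho$ and $\|v\|=\rho^{2m+1}$.
\end{lemma}

\begin{proof}
First notice that if $x$ is finite, $\|v\|>1$ and $\ip{\bar x-b}{\bar e}\ne0$, then
\begin{equation}\label{full}
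\|v\|^2=|\mu_b|\le\|M_b\|^2\le\|v\|^2 .
\end{equation}
For real $a\neq0$ and $b$, neither of the equations $\ip ae=0$ and $\ip{x-b}e=0$ holds on a whole component of the variety of isotropic lines. This proves the lemma for regular lines.

Now consider a derived line whose parent satisfies the lemma. Then $\|M^*\|=\rho>1$, and (\ref{derived}) gives
\begin{equation}\label{mu}
\|M_c\|=\rho,\qquad\mu_c=\mu^*\bigl(1+O(\rho^{-2})\bigr),\qquad\|v\|=\rho^{2m+1}.
\end{equation}
By (\ref{foot}) the line contains a finite point $x$ with $\bar x=c$. Its limit direction is the image under $G$ of that of the parent, so it is not orthogonal to a non-zero real vector. In particular $\ip{c-b}{\bar e}\ne0$ for $b\ne c$, and (\ref{full}) applies.
\end{proof}

\begin{proposition}\label{invariance}
The reflection of an admissible line in a real sphere or hyperplane, at any of their intersection points over $\F$, is admissible.
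\end{proposition}

We first deduce the theorem from this proposition.

\begin{proof}[Proof of Theorem \ref{limit}(ii)]
We use the embedding of Section \ref{isotropic}. By Proposition \ref{invariance} all the lines $(x_j,v_j)$ are admissible. By (\ref{start}), $x_0$ is even and $v_0$ is odd. Suppose that $x_j$ is even and $v_j$ is odd.

If $X_{j+1}$ is a hyperplane $\ip ax=d$, then $S_j=(d-\ip a{x_j})/\ip a{v_j}$ is odd. If it is a sphere with center $c$ and radius $r$, then
$$
S_j=-\ip{x_j-c}{v_j}\pm\sqrt{r^2-\mu_c}\,.
$$
The entries of $M_c$ are odd, so the least of their orders is an odd integer $-s$. By (\ref{key}) we have $s>0$, and the even series $r^2-\mu_c$ has order exactly $-2s$. Its square roots therefore lie in $\epsilon^{-s}\kappa[[\epsilon^2]]$, and $S_j$ is odd again.

In both cases $x_{j+1}=x_j+S_jv_j$ is even and $v_{j+1}=\sigma_{x_{j+1}}v_j$ is odd. The claim follows by induction.
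\end{proof}

The proof of Proposition \ref{invariance} needs two computations.

\begin{lemma}\label{twopoints}
Let a line have $V=\|v\|$ and $\rho=\|M_c\|$, where $1<\rho\le V$ and $|\mu_c|=\rho^2$. Then it meets the real sphere with center $c$ and radius $r$ at two points, which we call far and near. The vector reflected at the far point is
\begin{equation}\label{up}
v'=\frac{4\mu_c}{r^2}\bigl(v+O(V/\rho^2)\bigr).
\end{equation}
If $V=\rho$, the near point is finite. If $V\ge\rho^3$, the vector reflected at the near point is
\begin{equation}\label{down}
v'=\frac{r^2}{4\mu_c}\bigl(v+O(V/\rho^2)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Take $q$ as in (\ref{foot}), so that $\|q\|=\rho/V\le1$, and put $D=\ip qv$. Then $D^2=-\mu_c+O(1)$, so $|D|=\rho$. The intersection points are $c+q+\ell v$, where
$$
\ell^2+2D\ell+\ip qq-r^2=0 .
$$
One root is $O(1/\rho)$. It gives the near point, which is finite if $V=\rho$. The other root is $-2D+O(1/\rho)$. For either root the reflection law and the quadratic equation give
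$$
r^2v'=r^2v-2(D+\ell)(q+\ell v)=\bigl(\ip qq-\ell^2\bigr)v-2(D+\ell)q .
$$
Hence
$$
r^2v'=-\ell^2v+O(\rho^2/V).
$$

For the far root, $-\ell^2=4\mu_c+O(1)$. Since $\rho^2/V\le V$, this gives (\ref{up}).

If $V\ge\rho^3$, then $\ip qq=O(\rho^{-4})$. From the product of the roots we find for the near root
$$
\ell=\frac{r^2}{2D}\bigl(1+O(\rho^{-2})\bigr),\qquad
-\ell^2=\frac{r^4}{4\mu_c}\bigl(1+O(\rho^{-2})\bigr).
$$
Since now $\rho^2/V\le V/\rho^4$, this gives (\ref{down}).
\end{proof}

\begin{lemma}\label{moebius}
Let a derived line be reflected at a finite point $y$ of a real hyperplane, or of a real sphere not centered at its vertex. Then the new line is derived, with the same parent and level.
\end{lemma}

\begin{proof}
Let $c$ be the vertex and $\rho$ the scale, so that $V=\|v\|\ge\rho^3$. We mark the data of the new line by a prime. Let $g$ be the reflection in the hyperplane or the inversion in the sphere. Then $c'=g(c)$ is a point of $\R^n$, and $dg_c=\lambda_1^{-1}G_1$ with $\lambda_1>0$ and $G_1$ real orthogonal.

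Let $\xi$ be a real constant vector field or a real infinitesimal rotation about $c'$. Its pull-back $\eta=g^*\xi$ belongs to the Lie algebra of the M\"obius group. So $\eta$ is a real polynomial field of degree at most two, and the symmetric part of its Jacobian matrix is $\varphi\cdot{\rm Id}$ with $\varphi$ affine. On the wall we have $g(y)=y$ and $dg_y=\sigma_y$. Therefore
$$
\ip{\xi(y)}{v'}=\ip{\eta(y)}v .
$$
Take the point $x=c+q$ of (\ref{foot}) on the incoming line, with $\|q\|=\rho/V$. Both $x$ and $y$ are finite, so $y=x+tv$ with $|t|\le1/V$. Since $\ip vv=1$,
$$
\ip{\eta(y)}v=\ip{\eta(x)}v+t\,\varphi(x+tv/2)=\ip{\eta(c+q)}v+O(1/V).
$$

If $\xi=a$ is constant, then $\eta(c+q)=\lambda_1G_1^{-1}a+O(\|q\|)$. If $\xi(z)=A(z-c')$ with $A$ skew-symmetric, then $\eta(c+q)=G_1^{-1}AG_1q+O(\|q\|^2)$. Since $a$ and $A$ are arbitrary, we obtain
$$
v'=\lambda_1G_1v+O(\rho),\qquad M'_{c'}=G_1M_c+O(\rho^2/V).
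$$
Here $\rho\le V/\rho^2$ and $\rho^2/V\le1/\rho$. So (\ref{derived}) holds for the new line, with $c'$, $\lambda_1\lambda$, $G_1G$ in place of $c$, $\lambda$, $G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{invariance}]
There are three cases.

Case 1. The wall is a hyperplane. By Lemma \ref{size} the limit direction is not parallel to it, so the intersection point is finite. We apply Lemma \ref{reflection} to a regular line and Lemma \ref{moebius} to a derived one.

Case 2. The wall is a sphere with center $b$, and the line is regular or has a vertex different from $b$. By Lemma \ref{size} we have $\|M_b\|=\|v\|$ and $|\mu_b|=\|v\|^2$. The near point is finite, and there we argue as in Case 1. At the far point $M_b$ is preserved and (\ref{up}) holds with $V=\rho$. So the reflected line is derived, with vertex $b$ and level $1$, and its parent is the incoming line.

Case 3. The line is derived, of level $m$ and scale $\rho$, and the wall is a sphere centered at its vertex $c$. Then $M_c$ is preserved and $V=\rho^{2m+1}\ge\rho^3$. By (\ref{mu}), (\ref{up}) and (\ref{down}), the reflected line satisfies (\ref{derived}) with another $\lambda$ and with $m\pm1$ in place of $m$. So it is admissible, except possibly when the new level is $0$.

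In the remaining situation the reflected line satisfies
$$
M'_c=GM^*+O(1/\rho),\qquad v'=\lambda Gv^*+O(1/\rho).
$$
Consider the real similarity $h(z)=c+\lambda^{-1}G(z-c^*)$, and let $M^*_b$ be the angular momentum of the parent with respect to $b$. By (\ref{shift}),
$$
M'_{h(b)}=GM^*_b+O(1/\rho)\qquad\text{for every real point }b.
$$
If the parent is regular, the reflected line has a finite point by (\ref{foot}). Its limit line is the image under $h$ of the limit line of the parent, so it is regular.

If the parent is derived, with vertex $b$, level $m_1$ and scale $\rho_1$, then $\rho=\rho_1^{2m_1+1}$. The errors $O(1/\rho)$ are smaller than those allowed in the relations (\ref{derived}) for the parent. So the reflected line satisfies these relations too, with vertex $h(b)$ and with other $\lambda$ and $G$. Hence it is admissible.
\end{proof}

\end{document}
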